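\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sExt}{\mathcal{E}xt}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Rational Cubic Sixfolds Containing a Three-Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

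\begin{abstract}
We prove the integral Hodge conjecture for every smooth complex cubic sixfold which contains a $\PP^3$.
Such a sixfold is therefore rational whenever it has a Hodge class of odd degree on the quadrics residual to the $\PP^3$.
We obtain infinitely many $44$-dimensional families of rational cubic sixfolds, whose union is dense in the $52$-dimensional moduli space of cubic sixfolds with a $\PP^3$.
This extends Hassett's theorem on cubic fourfolds with a plane to dimension six.
The main step is a construction of semiregular modules over the Clifford algebra by modifications along rational curves.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth complex cubic hypersurface of dimension $2m$ which contains a linear space $P$ of dimension $m$.
Projection from $P$ makes $X$ birational to a bundle of $m$-dimensional quadrics over $\PP^m$.
These quadrics have class $Q=h^m-P$, where $h$ is the hyperplane class.
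If an algebraic cycle has odd intersection number with $Q$, then by Springer's theorem the bundle has a rational section, and $X$ is rational.

For $m=2$, Hassett showed that a Hodge class of odd degree on $Q$ suffices (\cite{Has99}).
This gives infinitely many families of rational cubic fourfolds, dense among those with a plane.
Here the obstruction to a section is the Clifford class, a Brauer class on a $K3$ surface, and the Lefschetz $(1,1)$-theorem controls its vanishing.
Galluzzi and van Geemen worked out how this class specializes (\cite{GvG23}).
Using their results and those of Gu\'er\'e (\cite{Gu26}), Singh has now determined all rational cubic fourfolds with a plane (\cite{Si26}).
The very general cubic fourfold is irrational by \cite{KKPY25}.

Much less is known about rational cubics of higher dimension.
The classical examples contain two disjoint $m$-planes. For sixfolds they depend on $48$ of the $56$ moduli.
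Further examples, with far fewer moduli, arise by adding two cubes to the equations of Hassett's fourfolds.
As far as we know, Hassett's theorem has not been extended to any $m\geq3$.

We extend it to $m=3$.
Our main result, Theorem \ref{ihc}, is that \emph{every integral Hodge class on a smooth cubic sixfold containing a $\PP^3$ is algebraic}.
In Theorem \ref{rational} we deduce that \emph{such a sixfold is rational if it has a Hodge class of odd degree on $Q$, and that these rational sixfolds are dense in the $52$-dimensional locus of cubic sixfolds with a $\PP^3$}.
They include infinitely many families of dimension $44$.

Hassett's argument does not carry over.
The Clifford class now lives on the function field of $\PP^3$ and is ramified along a surface of degree seven, so it never vanishes.
A section forces its index to be two.
One thus faces a period-index problem on a threefold, and the Lefschetz theorem does not decide it.
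Instead we deform modules over the Clifford algebra.
The method comes from de Jong (\cite{dJ04}), who removed the obstructions to deforming an Azumaya algebra on a surface by modifying it.
We show that on $\PP^3$ modifications along suitable rational curves remove all obstructions except those seen by Hodge theory.
These curves exist because the degree of the discriminant is less than eight.
The semiregularity theorem of Buchweitz and Flenner (\cite{BF03}) then carries algebraic classes along their Hodge loci.
Starting from the cubics with two disjoint three-spaces, we pass from one Hodge locus to another until all are reached.

We borrow several other ideas.
The smoothing of trees of rational curves is due to Koll\'ar, Miyaoka and Mori (see \cite{Ko96}), and gluing sections along rational curves is in the spirit of \cite{BdS09}.
Green's density criterion was applied to the integral Hodge conjecture by Voisin (\cite{Vo06}).
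Deformations of objects along Hodge loci are used for that conjecture in \cite{Pe22}, and for the period-index problem in \cite{HP24}.

\section{Cubic sixfolds containing a three-space}

\subsection{The quadric bundle}
Fix $P=\{y_0=\dots=y_3=0\}\subset\PP^7$.
Let $U$ be the space of cubic forms which vanish on $P$ and define a smooth sixfold $X$.
The blow-up $\PP$ of $\PP^7$ along $P$ is the bundle of lines in $\cE=\cO^4\oplus\cO(-1)$ over $B=\PP^3$.
The blow-up $Y$ of $X$ along $P$ is a smooth very ample divisor in $\PP$, defined by a quadratic form $q$ on $\cE$ with values in $\cO(1)$.
As $X$ contains no $\PP^4$, the quadric bundle
$$
\pi:\,Y\longrightarrow B
$$
is flat. Its discriminant $\Delta\subset B$ has degree seven.
Let $B^\circ\subset B$ be the open set where $q$ has rank at least four.
Over $\Delta\cap B^\circ$ the fibers are cones with two rulings by planes, and the rulings define an \'etale double cover.

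\begin{lemma}\label{disc}
The set $B-B^\circ$ has dimension at most one, and $\Delta\cap B^\circ$ is smooth.
The double cover is non-trivial over each component of $\Delta\cap B^\circ$.
\end{lemma}

\begin{proof}
The inverse image $Y_L$ of a general line $L$ is smooth.
If a fiber over $L$ had rank at most three, its vertex would contain a line. The derivative of $q$ along $L$ would have a zero on this line, giving a singular point of $Y_L$.
So $L\subset B^\circ$.
Near a point of rank four, $q$ is the sum of a non-degenerate form and $\langle\delta\rangle$, where $\delta$ defines $\Delta$. Smoothness of $Y$ at the vertex means $d\delta\neq0$.

Suppose that the rulings can be labelled $\pm$ over a component $\Delta_1$.
Choose a two-dimensional family of planes in the rulings $+$, of degree $n>0$ over $\Delta_1$, and let $W$ be the four-cycle swept out by it.
Let $\Pi_\pm$ be planes of the two rulings over a point of $L\cap\Delta_1$.
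Two distinct planes of one ruling meet transversally in $Y_L$ at the vertex, so $W\cdot\Pi_+=n$.
The cycle $\Pi_++\Pi_-$ is a hyperplane section of a fiber and can be moved off $W$, so $W\cdot\Pi_-=-n$.
But $\Pi_+$ and $\Pi_-$ have the same class in $H_4(Y)\cong H_4(\PP)$.
\end{proof}

\subsection{Lattices}\label{lattices}
Let $H=H^6(X,\ZZ)$, a unimodular lattice. One has $h^3\cdot h^3=3$, $h^3\cdot P=1$ and $P\cdot P=-5$.
The lattice $H^6(Y,\ZZ)$ is the orthogonal sum of $H$ and $\langle h^2e,he^2\rangle$, where $e$ is the exceptional divisor.
We call a class \emph{algebraic} if it is the class of a cycle with integer coefficients. A class in $H$ is algebraic on $X$ if and only if it is so on $Y$.

Some $X$, for example the Fermat cubic, contain a three-space $P'$ disjoint from $P$.
The normal bundle of $P'$ is the kernel of a map $\cO(1)^4\to\cO(3)$ given by a regular sequence of quadrics, so it has no sections.
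Hence these cubics form a locus of codimension $20-16=4$ in $U$.

\begin{lemma}\label{mono}
A subgroup $G\subset H$ which is invariant under $\pi_1(U)$ and contains $h^3$ and $P'$ is equal to $H$.
\end{lemma}

\begin{proof}
The lattice $\Lambda=\langle h^3,P\rangle^\perp\subset H$ is the vanishing lattice of $Y\subset\PP$.
By Lefschetz theory (\cite{La81}) it is generated by the vanishing cycles $v$. These are conjugate up to sign, and the monodromy group contains the reflections $x\mapsto x+(x\cdot v)v$.
The Gram matrix of $h^3,P,P'$ has the squarefree determinant $85$, so these classes span a primitive sublattice.
Thus some element of $\Lambda$ has product one with $P'$, and the integers $P'\cdot v$ have no common factor.
The group $G$ contains $(P'\cdot v)v$, hence $(P'\cdot v)v'$ for all vanishing cycles $v,v'$. So $\Lambda\subset G$.
Finally, the map $x\mapsto(x\cdot h^3,x\cdot P)$ has kernel $\Lambda$ and sends $h^3,P'$ to the basis $(3,1),(1,0)$ of $\ZZ^2$.
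\end{proof}

\begin{lemma}\label{mult}
There is an integer $d>0$ such that $d\gamma$ is algebraic for every $X$ in $U$ and every Hodge class $\gamma\in H^6(X,\ZZ)$.
\end{lemma}

\begin{proof}
By \cite[Cor.\ 4.4]{Vi13}, the rational Chow motive of the flat quadric threefold bundle $Y\to\PP^3$ is a sum of Tate motives and a twist of a summand of the motive of a smooth projective surface.
So a non-zero multiple of the identity of $H^6(Y,\ZZ)$ factors, by algebraic correspondences with integer coefficients, through $H^2$ of a possibly disconnected smooth projective surface.
The Lefschetz $(1,1)$-theorem gives an integer $d$ for this $X$.
The factorization at a very general point of an irreducible subvariety of $U$ spreads out to a dense open subset of that subvariety. We conclude by noetherian induction.
\end{proof}

\subsection{Hodge loci}\label{loci}
Let $\tilde U$ be the universal cover of $U$.
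For $b\in\tilde U$ we identify $H^6(X_b,\ZZ)$ with $H$, and we write $H_b\subset H_\RR$ for the space of real classes of type $(3,3)$.
Let $R$ be the Jacobian ring of $X_b$. By Griffiths' theory (\cite[Ch.\ 6]{Vo03}) the non-zero pieces of the primitive cohomology are
$$
H^{4,2}\cong R_1,\qquad H^{3,3}_{prim}\cong R_4,\qquad H^{2,4}\cong R_7,
$$
of dimensions $8,70,8$.
The Hodge locus $U_\lambda=\{b\in\tilde U:\lambda\in H_b\}$ of $\lambda\in H_\RR$ is locally defined by eight holomorphic equations.
Their derivative $\nabla\lambda:T_b\tilde U\to H^{2,4}$ is, up to a constant, the map $T_b\tilde U\to R_3$ followed by multiplication by the primitive part of $\lambda$.
The ring $R/(y_0,\dots,y_3)$ is a complete intersection of four quadrics in four variables.
So the image of $T_b\tilde U$ in $R_3$ has codimension four, and our cubics have $52$ moduli.

\begin{definition}
A class $\lambda\in H_b$ is \emph{transversal} to a complex submanifold $W\ni b$ if $\nabla\lambda$ maps $T_bW$ onto $H^{2,4}$.
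It is \emph{regular} at $b$ if it is transversal to $\tilde U$.
\end{definition}

\begin{lemma}\label{green}
If $W$ has codimension at most eight, the classes transversal to $W$ are dense in $H_b$.
\end{lemma}

\begin{proof}
The image $V$ of $T_bW$ in $R_3$ has codimension at most $12$.
For $0\neq\ell\in R_1$, the ring $R/(\ell)$ is a quotient of a complete intersection of seven quadrics in seven variables.
Hence $\dim\ell R_3\geq70-35$ and $\dim\ell V\geq23$.
By Macaulay duality, $\lambda V\neq R_7$ if and only if $\lambda$ is orthogonal to $\ell V$ for some $\ell\neq0$.
These $\lambda\in R_4$ form a closed algebraic subset of dimension at most $7+47<70$.
The real points of its complement are dense among the real classes.
\end{proof}

Let $\lambda$ be regular at $b$.
By the implicit function theorem, $b$ has a neighborhood $\Omega$ with the following property.
For all $\mu$ in an open neighborhood of $\lambda$ in $H_\RR$, the set $U_\mu\cap\Omega$ is a connected submanifold of codimension eight which varies continuously with $\mu$, and $\mu$ is regular along it.
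We call it a \emph{leaf} of $\mu$.
If $\lambda$ is transversal to $W$ and $\mu$ is close enough to $\lambda$, this leaf meets $W$ in a point close to $b$.

\section{Modules over the Clifford algebra}

\subsection{The Clifford algebra}\label{cliff}
Let $\cB$ be the sheaf of even Clifford algebras of $q$ on $B$.
A \emph{module} is a coherent right $\cB$-module, and it is \emph{projective} if it is locally a summand of a free module. Homomorphisms and extensions of modules are taken over $\cB$.

We use the following result of Kuznetsov (\cite[\S4]{Ku08}).
There is a vector bundle $\mathcal S$ on $Y$ with a left action of $\cB$, defined on the whole family over $U$, such that
$$
\Phi:\,D^b(B,\cB)\longrightarrow D^b(Y),\qquad \Phi(E)=\pi^*E\otimes^{\mathbf L}_{\pi^*\cB}\mathcal S,
$$
is fully faithful. Its image and three twists of $\pi^*D^b(B)$ form a semiorthogonal decomposition.
So $K_0(Y)$ is generated by the image of $\Phi$ and by line bundles from $\PP$.
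Since $Y$ is smooth, full faithfulness also shows that the higher $\Ext$ groups between two modules eventually vanish.
Thus the high syzygies in a resolution of a module by sums of modules $\cB(n)$ are projective.
Using even and odd syzygies, we can represent any class in $K_0(B,\cB)$ by a projective module, up to the classes $[\cB(n)]$.

\'Etale locally on $B^\circ$, the form $q$ is the sum of two hyperbolic planes and $\langle\delta\rangle$, and $\cB$ is the algebra of $2\times2$ matrices over
$\left(\begin{smallmatrix}\cO&\cO\\ \delta\cO&\cO\end{smallmatrix}\right)$.
Projective modules are then locally sums of copies of two modules $L_\pm$ of rank four over $\cO$.
One has $\sEnd(L_\pm)=\cO$. The sheaves $\sHom(L_\pm,L_\mp)$ are free of rank one, and their generators compose to $\delta$.
Along $\Delta$ the two modules correspond to the two rulings.
By Lemma \ref{disc}, a projective module of rank $4r$ is therefore locally isomorphic to $L_+^{r/2}\oplus L_-^{r/2}$.

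We write $[\cB,\cB]$ for the $\cO_B$-submodule spanned by the commutators.

\begin{lemma}\label{cocenter}
One has $h^2(B,\cB/[\cB,\cB])\leq8$.
\end{lemma}

\begin{proof}
Antisymmetrization gives $\cB=\cO\oplus(\wedge^2\cE)(-1)\oplus(\wedge^4\cE)(-2)$.
Up to a constant, the commutator with $u\wedge v$ is the derivation induced by $x\mapsto q(v,x)u-q(u,x)v$, so it preserves the summands.
Let $\mathcal I$ be the span of these commutators.

Where $q$ has rank at least three, $\mathcal I$ contains the second summand.
Indeed, for two vectors $u,v$ of an orthogonal basis of a fiber there is a third one, $w$, with $q(w)\neq0$, and $[u\wedge w,w\wedge v]$ is a non-zero multiple of $u\wedge v$.
The third summand is $\cE^\vee(-3)$. There the commutators are the linear forms $\phi(v)q(u,-)-\phi(u)q(v,-)$, which span the image of $q$.
Thus $\cB/\mathcal I$ is the sum of $\cO$, a sheaf of dimension at most one, and the cokernel $\mathcal C$ in
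$$
0\longrightarrow\cE(-4)\stackrel{q}{\longrightarrow}\cE^\vee(-3)\longrightarrow\mathcal C\longrightarrow0~.
$$
So $h^2(\cB/\mathcal I)=h^2(\mathcal C)=h^3(\cE(-4))=8$.
The sheaf $[\cB,\cB]/\mathcal I$ is torsion and has no $H^3$, and the lemma follows.
\end{proof}

\subsection{Good curves}
A projective module $E$ is called \emph{large} if it locally has $\cB^5$ as a summand. Its rank is then $4r$ with $r\geq20$.
Let $\cA=\sEnd(E)$.

Let $\rho:Z(E)=Z\to B^\circ$ be the open subset of the relative Quot scheme which parametrizes the four-dimensional quotients of the fibers of $E$ that are projective over the fibers of $\cB$.
Locally on $B^\circ$ it is covered by the two spaces of surjections $E\to L_\pm$ modulo scalars.
So $\rho$ is smooth. Its fibers outside $\Delta$ are spaces $\PP^{r-1}$, and those over $\Delta$ have one component for each ruling.
By Lemma \ref{disc}, the inverse image of any irreducible surface is irreducible.

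The universal sequence $0\to K\to\rho^*E\to M\to0$ is locally split. It defines three vector bundles of rank $r-1$ on $Z$:
$$
T=\sHom(K,M),\qquad \cN=\sHom(M,K)\subset\rho^*\cA,\qquad \cG=\cN^\vee\otimes\rho^*\omega_B~.
$$
The first is the relative tangent bundle of $\rho$.
Composition gives a map $T\to\cN^\vee$. Locally it is a diagonal matrix in which $r/2$ entries are $\delta$ and the others are $1$.

\begin{definition}
A \emph{good curve} is a map $f:\PP^1\to Z$ such that $\rho f$ is not constant, $f^*T$ is ample and $H^0(f^*\cG)=0$.
\end{definition}

\begin{proposition}\label{exist}
Let $E$ be large. There is a surface $\Sigma\subset B$ such that for all $n\gg0$ there is an exact sequence
$$
0\longrightarrow E'\longrightarrow E\longrightarrow\cB(n)|_\Sigma\longrightarrow0
$$
in which $E'$ is large and $Z(E')$ contains a good curve.
\end{proposition}

\begin{proof}
Let $C\subset B^\circ$ be a smooth rational curve of degree $12$ which meets $\Delta$ transversally.
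By Tsen's theorem $\cB|_C$ is generically a matrix algebra.
It is a hereditary order, so its torsion free modules are projective.
Hence there is an exact sequence $0\to K\to E|_C\to M\to0$ with $M$ projective of rank four.
For any such sequence the bundles $T$ and $\cG$ on $C$ satisfy
\begin{equation}\label{gap}
\deg\cG\,=\,\deg T+12\cdot7\cdot\tfrac r2-12\cdot4\,(r-1)\,=\,\deg T-6r+48~.
\end{equation}

Let $\Sigma$ be a general surface of high degree. It meets $C$ in $k$ distinct points outside $\Delta$.
Near each of these points $p$ we split $E|_C=K\oplus M$ and pass to a submodule of one of two kinds:
\begin{enumerate}
\item $K'\oplus M$, where $K/K'$ is a sum of four simple modules at $p$;
\item $K'\oplus M(-p)$, where $K/K'$ is a sum of three simple modules at $p$.
\end{enumerate}
In both cases the quotient is isomorphic to the fiber of $\cB$ at $p$.
We get a submodule $E'_C\subset E|_C$ with a rank four quotient, and new bundles $T',\cG'$.
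These arise from $T,\cG$ by allowing a simple pole along a subspace of dimension four or three of the fiber at $p$, and in the second case by twisting with $\cO(-p)$ as well.
If $j$ of the points are of the second kind, then $\deg T'=\deg T+4k-rj$.
For $k$ large we can choose $0\leq j\leq k$ with
$$
r-1\,\leq\,\deg T'\,\leq\,2r-2~.
$$

We claim that for general subspaces $T'$ is balanced, that is, the degrees of its line bundle summands differ by at most one.
This is an open condition on a product of Grassmannians, so one example suffices.
Write $T=\bigoplus_{i=1}^{r-1}\cO(a_i)$.
For $k$ large there are integers $0\leq n_i\leq k$ with sum $4k-j$ such that the $a_i+n_i$ differ by at most one.
List the index $1$ a total of $n_1$ times, then $2$ a total of $n_2$ times, and so on. Deal this list cyclically to the $k$ points, beginning with those of the first kind.
Each point receives four or three distinct indices, according to its kind. Allowing poles in these summands gives the example.
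The same argument shows that $\cG'$ is balanced for general subspaces.

Thus $T'$ is ample. By \eqref{gap} we have $\deg\cG'\leq46-4r\leq-(r-1)$, so $H^0(\cG')=0$.

For $n\gg0$ consider the maps $E\to\cB(n)|_\Sigma$ which restrict at the $k$ points to the chosen quotient maps.
Their values at any other point of $\Sigma$ are arbitrary.
Surjectivity at a point can be tested modulo the radical. There it amounts to the surjectivity of matrices with $s\geq1$ rows and at least $5s$ columns, which fails in codimension at least five.
So the general such map is surjective.
Locally it lifts to a surjection $E\to\cB$, which shows that its kernel $E'$ is locally isomorphic to $E$.
Since $E'|_C=E'_C$, we have found a good curve in $Z(E')$.
\end{proof}

\subsection{Removing obstructions}
The obstruction space $\Ext^2(E,E)=H^2(\cA)$ is dual to $H^1(\cA^\vee\otimes\omega_B)$.
The inclusion $\cN\subset\rho^*\cA$ gives, for each good curve $f$, a map
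$$
f^*:\,H^1(B,\cA^\vee\otimes\omega_B)\longrightarrow H^1(\PP^1,f^*\cG)~.
$$

\begin{proposition}\label{detect}
Suppose that $E$ is large and that $Z$ contains a good curve. Then the intersection of the kernels of all these maps has dimension at most eight.
\end{proposition}

\begin{proof}
Let $\xi$ be in the intersection, and let $\tau$ be the $\cG$-torsor which it defines on $Z$.
On each good curve $\tau$ has exactly one section. We first show that $\tau$ is trivial.

Let $g:C\to Z$ be a map from a tree of rational curves with $H^0(g^*\cG)=0$. Assume that each component is a good curve or a line in a fiber over $B-\Delta$, and that at least one is good.
The tangent bundle of $Z$ is globally generated on each component, so $g$ can be smoothed (\cite[II.7.6]{Ko96}).
As $g^*T$ is ample, the general curve in the smoothing is good.
The spaces $H^1(\cG)$ form a vector bundle over the base of the smoothing, because $H^0(\cG)=0$.
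It follows that $g^*\tau$ is trivial.

The good curves are parametrized by a smooth scheme, and the evaluation map from the universal curve to $Z$ is smooth. Let $Z'\subset Z$ be its open image.
The sections on the good curves form a section of the pull-back of $\tau$ to the universal curve.
Two good curves through a point $z$ can be joined to a tree as above, so their sections agree at $z$.
Hence the section descends to $Z'$.

Suppose that a prime divisor $D\subset Z$ is disjoint from $Z'$.
If $D$ does not dominate $B$, it is the inverse image of a surface, and then it meets every good curve.
So $D$ dominates $B$. Take a general line in a general fiber. It has positive intersection with $D$.
Attach good curves to it at three points of $Z'$.
On the line $\cG$ is $\cO(2)\oplus\cO(1)^{r-2}$, so $\cG$ has no sections on this tree.
A smoothing is then a good curve which meets $D$, a contradiction.
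Thus $Z-Z'$ has codimension at least two, and the section extends to $Z$.

By the Leray spectral sequence, $\xi$ maps to zero in $H^1(B^\circ,\rho_*\cN^\vee\otimes\omega_B)$.
We claim that on $B^\circ$ the restriction $\cA^\vee\to[\cA,\cA]^\vee$ factors through $\rho_*\cN^\vee$.
Outside $\Delta$ we have $\rho_*\cN^\vee=[\cA,\cA]^\vee$, since $H^0(T_{\PP^{r-1}})=\mathfrak{sl}_r^\vee$.
So a local section of $\rho_*\cN^\vee$ gives a linear form on $[\cA,\cA]$, possibly with poles along $\Delta$.
This form is regular on $z^*\cN$ for every \'etale local section $z$ of $\rho$, and it suffices to see that these subsheaves span $[\cA,\cA]$.

Write locally $E=L_1\oplus\dots\oplus L_r$ with $L_i=L_\pm$, and let $\epsilon_{ij}$ generate $\sHom(L_j,L_i)$.
Then $[\cA,\cA]$ is spanned by the $\epsilon_{ij}$ and the $[\epsilon_{ji},\epsilon_{ij}]$ with $i\neq j$.
The element $\epsilon_{ij}$ lies in $z^*\cN$ for the projection $z:E\to L_j$.
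Its conjugate
$$
(1+\epsilon_{ji})\epsilon_{ij}(1-\epsilon_{ji})\,=\,\epsilon_{ij}+[\epsilon_{ji},\epsilon_{ij}]-\epsilon_{ji}\epsilon_{ij}\epsilon_{ji}
$$
lies in another such subsheaf, and the last term is a multiple of $\epsilon_{ji}$. This proves the claim.

So $\xi$ maps to zero in $H^1(B^\circ,[\cA,\cA]^\vee\otimes\omega_B)$.
The same holds on $B$, because this sheaf is reflexive and $B-B^\circ$ has codimension at least two.
Thus $\xi\in\Ext^1_\cO(\cA,\omega_B)$ restricts to zero on $[\cA,\cA]$, and it comes from
$$
\Ext^1_\cO(\cA/[\cA,\cA],\omega_B)\,=\,H^2(\cA/[\cA,\cA])^\vee~.
$$
As $E$ is locally a projective generator, Morita invariance gives $\cA/[\cA,\cA]\cong\cB/[\cB,\cB]$. Now apply Lemma \ref{cocenter}.
\end{proof}

\begin{proposition}\label{kill}
Under the same hypotheses there is an exact sequence
$$
0\longrightarrow E'\longrightarrow E\longrightarrow M\longrightarrow0\qquad\mbox{with}\quad\dim\Ext^2(E',E')\leq8~,
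$$
where $M$ is a projective $\cB|_C$-module on a disjoint union $C$ of smooth rational curves.
\end{proposition}

\begin{proof}
Choose finitely many good curves $f_i$ such that the common kernel of the $f_i^*$ has dimension at most eight.
This bound persists under small deformations of the $f_i$.
Since $H^1(f_i^*T)=0$, all deformations of $\rho f_i$ lift to $Z$.
So we may assume that the $\rho f_i$ are embeddings with disjoint images.
Let $C$ be the union of these images, with normal bundle $N$.
The $f_i$ define a quotient $M$ of $E|_C$ and bundles $T,\cN,\cG$ on $C$. Let $E'$ be the kernel of $E\to M$.

On $C$ we have exact sequences
$$
0\to\cO\to\sHom(E,M)\to T\to0,\qquad 0\to\cN\to\sHom(M,E|_C)\to\cO\to0~.
$$
The first gives $\Ext^i(E,M)=0$ for $i>0$, hence $\Ext^2(E,E')=H^2(\cA)$.

Locally $M$ is the restriction of a projective module on $B$. So the Koszul resolution gives $\sExt^i(M,M)=\wedge^iN$, and it shows that the only non-zero $\sExt^i(M,E)$ is
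$$
\sExt^2(M,E)\,=\,\sHom(M,E|_C)\otimes\det N~.
$$
We have $H^1(N)=H^1(\det N)=0$, and $H^1(\cN\otimes\det N)=H^0(\cG)^\vee=0$ by Serre duality.
By the second sequence, $\Ext^3(M,E)=0$, and
$$
\Ext^2(M,E)\longrightarrow\Ext^2(M,M)=H^0(\det N)
$$
is surjective with kernel $H^0(\cN\otimes\det N)$.
Therefore $\Ext^3(M,E')=0$, and $\Ext^2(M,E')$ maps onto this kernel.
The exact sequence
$$
\Ext^2(M,E')\longrightarrow\Ext^2(E,E')\longrightarrow\Ext^2(E',E')\longrightarrow0
$$
now identifies $\Ext^2(E',E')$ with the cokernel of
$$
H^0(\cN\otimes\det N)\,\subset\,H^0(\cA|_C\otimes\det N)=\Ext^2_\cO(\cO_C,\cA)\longrightarrow H^2(\cA)~.
$$
This map is Serre dual to the sum of the $f_i^*$.
\end{proof}

\section{Deformations of algebraic classes}

\subsection{Semiregularity}
A coherent sheaf $\cF$ on $Y$, with Atiyah class $at(\cF)$, has a semiregularity map
$$
\sigma_\cF:\,\Ext^2(\cF,\cF)\longrightarrow H^4(Y,\Omega^2)\cong\CC^8,\qquad\xi\longmapsto\mathrm{tr}\big(at(\cF)^2\circ\xi\big)~.
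$$
We need three of its properties.
\begin{enumerate}
\item[(a)] Its image contains the contraction of $\ch_3(\cF)$ with any element of $H^1(T_Y)$ (\cite[Cor.\ 4.3]{BF03}).
\item[(b)] Suppose that $\sigma_\cF$ is injective, and that $Y$ is deformed over a smooth germ along which $\ch_3(\cF)$ remains of type $(3,3)$.
Then $\cF$ extends to a flat family of sheaves over the germ (\cite[Thm.\ 5.1 and its proof]{BF03}, see also \cite{Pr24}).
\item[(c)] If $\iota:\cF'\to\cF$ is injective and $\Ext^2(\cF,\cF/\cF')=0$, then the image of $\sigma_{\cF'}$ contains that of $\sigma_\cF$.
\end{enumerate}
For (c), note that any $\xi\in\Ext^2(\cF,\cF)$ can be written as $\iota\circ\xi_1$. Then $\sigma_{\cF'}(\xi_1\circ\iota)=\sigma_\cF(\xi)$, because the Atiyah class is functorial and the trace is cyclic.

\subsection{Algebraic classes along Hodge loci}

\begin{proposition}\label{deform}
Suppose that $X_b$ has an algebraic class which is regular at $b$.
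Then every algebraic class $\gamma$ on $X_b$ is algebraic at all points of each irreducible component of $U_\gamma$ through $b$.
\end{proposition}

\begin{proof}
Write $Y=Y_b$. Call a class in $K_0(Y)$ \emph{persistent} if, for all $t\in\tilde U$ near $b$, its Chern character is that of a class in $K_0(Y_t)$.
These classes form a subgroup, which contains the line bundles from $\PP$ and the $\Phi(\cB(n))$.
It also contains $\Phi(M)$ for any projective $\cB|_C$-module $M$ on a smooth curve $C$. Indeed, the obstructions to deforming $M$ along with $\cB|_C$ lie in $H^2(C,\sEnd(M))=0$.

Let $\gamma_1$ be a regular algebraic class.
Cycles representing $\gamma$ and $\gamma_1$ give classes $\kappa,\kappa_1\in K_0(Y)$ whose Chern characters have leading terms $\gamma,\gamma_1$.
By \S\ref{cliff} there are projective modules $E_1,E_2$ with
$$
\Phi(E_1)\equiv\kappa_1,\qquad\Phi(E_2)\equiv\kappa-\kappa_1
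$$
modulo persistent classes.
Put $E=E_1\oplus E_2\oplus\cB^5$.
By (a), the semiregularity map of the vector bundle $\Phi(E_1)$ is surjective, hence so is that of $\Phi(E)$.

Apply Proposition \ref{exist} to $E$, with $n$ so large that $\Ext^2(E,\cB(n)|_\Sigma)=0$.
Then apply Proposition \ref{kill} to the resulting module $E'$. We obtain $E''\subset E'$ with $\Ext^2(E',E'/E'')=0$.
Both quotients are locally restrictions of projective modules to subvarieties of $B$. Since $\pi$ is flat, $\Phi$ takes them to sheaves, and it takes both sequences to exact sequences of sheaves.

By (c), the semiregularity map of the sheaf $\cF=\Phi(E'')$ is surjective.
Its source is $\Ext^2(E'',E'')$, of dimension at most eight, so it is injective.
Moreover $\cF\equiv\kappa$, so $\ch_3(\cF)$ remains of type $(3,3)$ along $U_\gamma$ near $b$.
We apply (b) to a resolution of a component $W$ of $U_\gamma$ through $b$.
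For all $t$ in a non-empty open subset of $W$ we get a class $\kappa_t\in K_0(Y_t)$ with $\ch(\kappa_t)=\ch(\kappa)$.

The variety $Y_t$ is rationally connected, its cohomology is torsion free, and $H^1=H^3=0$.
So its cycle maps are injective in codimension one and two (\cite[Thm.\ 1]{BS83}).
As $\ch_i(\kappa_t)=0$ for $i\leq2$, we find successively that $\kappa_t$ is a combination of sheaves supported in codimension at least one, two and three.
Thus $\gamma=\ch_3(\kappa_t)$ is algebraic on $Y_t$.

Finally, the components of the relative Chow variety are proper, so the locus where $\gamma$ is algebraic is a countable union of closed analytic subsets of $\tilde U$.
It contains an open subset of $W$, hence all of $W$.
\end{proof}

\section{The integral Hodge conjecture}

\subsection{The main result}

\begin{theorem}\label{ihc}
Let $X$ be a smooth complex cubic sixfold which contains a $\PP^3$. Then every integral Hodge class on $X$ is algebraic.
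\end{theorem}

Outside the middle degree the cohomology is generated by the classes of linear sections and linear subspaces. The rest of this section treats $H=H^6(X,\ZZ)$.

\subsection{Dense cosets}\label{dense}
Let $d$ be as in Lemma \ref{mult}, and let $c\in H/dH$ be a coset.
Let $A_c\subset\tilde U\times H_\RR$ be the closure of
$$
\{(b,s\gamma):\ s\in\RR,\ \gamma\in c,\ \gamma\ \mbox{is algebraic on}\ X_b\}~,
$$
and let $D_c$ be the set of $b$ such that $\{b\}\times H_b\subset A_c$.
The spaces $H_b$ form a real vector bundle, so $D_c$ is closed.
We call $c$ \emph{dense} if $D_c=\tilde U$.

\begin{lemma}\label{start}
Suppose that a class $\gamma\in c$ is algebraic along a submanifold $W$ of codimension at most eight. Then $W\subset D_c$.
\end{lemma}

\begin{proof}
Let $b\in W$, and let $\lambda\in H_b$ be transversal to $W$.
A rational class $\mu$ close to $\lambda$ is a Hodge class at a point $b'\in W$ close to $b$.
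For sufficiently divisible $n$, the class $\gamma+n\mu$ lies in $c$ and is algebraic at $b'$.
Dividing by $n$ and letting $n$ grow gives $(b',\mu)\in A_c$. Hence $(b,\lambda)\in A_c$.
Such $\lambda$ are dense in $H_b$ by Lemma \ref{green}.
\end{proof}

\begin{lemma}\label{leaf}
A leaf which meets $D_c$ is contained in $D_c$.
\end{lemma}

\begin{proof}
Let $b\in D_c$ lie on a leaf of $\mu$. Write $(b,\mu)$ as a limit of pairs $(b_n,s_n\gamma_n)$ with $\gamma_n\in c$ algebraic at $b_n$.
For large $n$ the class $\gamma_n$ is regular at $b_n$, so it is algebraic along the leaf of $s_n\gamma_n$ by Proposition \ref{deform}.
These leaves lie in $D_c$ by Lemma \ref{start}, and they converge to the leaf of $\mu$.
\end{proof}

\begin{proposition}\label{spread}
If $D_c$ is not empty, then $c$ is dense.
In that case each non-empty submanifold of codimension at most eight has a point at which some class in $c$ is algebraic and regular.
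\end{proposition}

\begin{proof}
Let $b\in D_c$, and let $W$ be the leaf of a class which is regular at $b$. Then $W\subset D_c$.
Choose $\lambda\in H_b$ transversal to $W$.
For any $b'$ close to $b$ there is a class $\mu\in H_{b'}$ close to $\lambda$.
Its leaf contains $b'$ and meets $W$, so $b'\in D_c$ by Lemma \ref{leaf}.
Thus $D_c$ is open and closed, and $D_c=\tilde U$.

Now let $W$ be any submanifold of codimension at most eight, and let $\lambda$ be transversal to $W$ at a point $b$.
Approximate $(b,\lambda)$ by pairs $(b_n,s_n\gamma_n)$ as in the previous proof.
For large $n$ the leaf of $s_n\gamma_n$ meets $W$, and $\gamma_n$ is algebraic and regular along it.
\end{proof}

\subsection{Proof of Theorem \ref{ihc}}
We first show that all cosets are dense.
Let $c_1,c_2$ be dense.
By Propositions \ref{spread} and \ref{deform}, some $\gamma_1\in c_1$ is algebraic along a leaf, and at some point of this leaf a class $\gamma_2\in c_2$ is algebraic and regular.
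By Proposition \ref{deform}, $\gamma_1+\gamma_2$ is algebraic along a component of its Hodge locus.
The smooth part of this component has codimension at most eight, so $c_1+c_2$ is dense by Lemma \ref{start} and Proposition \ref{spread}.

The same two results show that the cosets of $h^3$ and $P'$ are dense, since these classes are algebraic along submanifolds of codimension zero and four.
So the dense cosets form a subgroup of the finite group $H/dH$.
It is invariant under monodromy, and by Lemma \ref{mono} it is the whole group.

Now let $\gamma$ be an integral Hodge class at $b$, and let $W$ be a component of $U_\gamma$ through $b$.
By Proposition \ref{spread} there is a point $b'\in W$ with a regular algebraic class $\gamma'\equiv\gamma\bmod d$.
Then $(\gamma-\gamma')/d$ is an integral Hodge class at $b'$, so $\gamma-\gamma'$ is algebraic at $b'$ by Lemma \ref{mult}.
Hence $\gamma$ is algebraic at $b'$. By Proposition \ref{deform} it is algebraic along $W$, and in particular at $b$.
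\qed

\section{Rational cubic sixfolds}

\subsection{Rationality and density}

\begin{theorem}\label{rational}
Let $X$ be a smooth cubic sixfold containing a three-space $P$, and let $Q=h^3-P$.
\begin{enumerate}
\item The quadric bundle $\pi$ has a rational section if and only if $X$ has an integral Hodge class $\gamma$ with $\gamma\cdot Q$ odd. In that case $X$ is rational.
\item These rational sixfolds include infinitely many irreducible families with $44$ moduli. Their union is dense, for the Euclidean topology, in the $52$-dimensional moduli space of cubic sixfolds containing a three-space.
\end{enumerate}
\end{theorem}

\begin{proof}
A class $\gamma\in H$ has degree $\gamma\cdot Q$ on the fibers of $\pi$, and the classes $h^2e,he^2$ have degree two.
So the component in $H$ of the class of a rational section has odd product with $Q$.
Conversely, a Hodge class with $\gamma\cdot Q$ odd is algebraic by Theorem \ref{ihc}.
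It gives a zero-cycle of odd degree on the generic fiber of $\pi$, which is a smooth quadric over $\CC(\PP^3)$.
By Springer's theorem this quadric has a rational point. Projection from that point shows that $X$ is rational.

For (2), let $b\in\tilde U$ and let $\lambda$ be regular at $b$.
The positive multiples of a small neighborhood of $\lambda$ form an open cone in $H_\RR$.
It contains arbitrarily large balls, hence a class $\gamma\equiv P'\bmod2$.
Then $\gamma\cdot Q$ is odd, and $\gamma$ is a regular Hodge class at a point as close to $b$ as we wish.
The component of its Hodge locus through this point has codimension eight, so it has $52-8=44$ moduli.
It defines an algebraic subvariety of $U$, since $\gamma$ is algebraic along it.
The union of these subvarieties is dense, so there are infinitely many of them.
\end{proof}

\subsection{Rank three lattices}
The very general $X$ in $U$ has $\langle h^3,P\rangle$ as its lattice of Hodge classes, because the monodromy acts irreducibly on $\Lambda_\QQ$, which is not of type $(3,3)$.
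Both generators have even product with $Q$, so $\pi$ has no rational section.

Consider a specialization for which this lattice has rank three.
We can change a third generator by a sign and by multiples of $P$ and $h^3-3P$. This brings the Gram matrix into the form
$$
\begin{pmatrix}3&1&0\\1&-5&\tau\\0&\tau&-2n\end{pmatrix},\qquad 0\leq\tau\leq8~.
$$
By Theorem \ref{rational} there is a section exactly for $\tau=1,3,5,7$.
These are the counterparts of the cases $\tau=1,3$ in \cite{GvG23}, where the Clifford class of a cubic fourfold is the vanishing Brauer class.

\subsection{Remark}
The criterion in Theorem \ref{rational} is sufficient for rationality, and we do not claim that it is necessary.
For fourfolds the analogous condition is not necessary (\cite{Si26}).
We leave open the rationality of the sixfolds with $\tau$ even, and also the integral Hodge conjecture for cubic sixfolds without a three-space.

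\begin{thebibliography}{KKPY25}

\bibitem[BdS09]{BdS09} I.~Biswas, J.~P.~dos Santos, \emph{On the vector bundles over rationally connected varieties}, C.~R.~Math. Acad. Sci. Paris 347 (2009), 1173--1176.

\bibitem[BS83]{BS83} S.~Bloch, V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983), 1235--1253.

\bibitem[BF03]{BF03} R.-O.~Buchweitz, H.~Flenner, \emph{A semiregularity map for modules and applications to deformations}, Compositio Math. 137 (2003), 135--210.

\bibitem[dJ04]{dJ04} A.~J.~de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. 123 (2004), 71--94.

\bibitem[GvG23]{GvG23} F.~Galluzzi, B.~van Geemen, \emph{Invariants of vanishing Brauer classes}, arXiv:2310.18200.

\bibitem[Gu26]{Gu26} J.~Gu\'er\'e, \emph{Integral Hodge structures and atoms of fourfolds}, arXiv:2610.40811.

\bibitem[Has99]{Has99} B.~Hassett, \emph{Some rational cubic fourfolds}, J. Algebraic Geom. 8 (1999), 103--114.

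\bibitem[HP24]{HP24} J.~Hotchkiss, A.~Perry, \emph{The period-index conjecture for abelian threefolds and Donaldson--Thomas theory}, arXiv:2405.03315.

\bibitem[KKPY25]{KKPY25} L.~Katzarkov, M.~Kontsevich, T.~Pantev, T.~Y.~Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem[Ko96]{Ko96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Ku08]{Ku08} A.~Kuznetsov, \emph{Derived categories of quadric fibrations and intersections of quadrics}, Adv. Math. 218 (2008), 1340--1369.

\bibitem[La81]{La81} K.~Lamotke, \emph{The topology of complex projective varieties after S.~Lefschetz}, Topology 20 (1981), 15--51.

\bibitem[Pe22]{Pe22} A.~Perry, \emph{The integral Hodge conjecture for two-dimensional Calabi--Yau categories}, Compositio Math. 158 (2022), 287--333.

\bibitem[Pr24]{Pr24} J.~P.~Pridham, \emph{Semiregularity as a consequence of Goodwillie's theorem}, Forum Math. Sigma 12 (2024).

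\bibitem[Si26]{Si26} S.~K.~Singh, \emph{Rationality of cubic fourfolds containing a plane}, arXiv:2611.39155.

\bibitem[Vi13]{Vi13} C.~Vial, \emph{Algebraic cycles and fibrations}, Doc. Math. 18 (2013), 1521--1553.

\bibitem[Vo03]{Vo03} C.~Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\bibitem[Vo06]{Vo06} C.~Voisin, \emph{On integral Hodge classes on uniruled or Calabi--Yau threefolds}, Adv. Stud. Pure Math. 45 (2006), 43--73.

\end{thebibliography}

\end{document}
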